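\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\se}[1]{\section{#1}\setcounter{equation}{0}}
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill\rule{2.1mm}{2.1mm}\medskip}
\newcommand{\X}{{\cal X}}
\newcommand{\Z}{{\cal Z}}
\newcommand{\N}{{\cal N}}
\newcommand{\PP}{{\bf CP}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\tr}{{\rm tr}}
\def\ke{K\"{a}hler-Einstein }
\def\WP{Weil-Petersson }

\begin{document}
\title{{\bf Degeneration of \ke Manifolds:}\\
{\Large {\bf Rate of Convergence and the \WP Completion}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that along every stable degeneration of manifolds with ample canonical bundle, the \ke metrics converge at the rate $1/|\log|t||$. We show that the optimal bound for the \WP metric, known for normal crossing degenerations, holds with no assumption on the singularities. We also prove the conjecture of Song, Sturm and Wang that the \WP completion of the moduli space is its normalized KSBA compactification.
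\end{abstract}

\se{Introduction}
By the theorem of Aubin and Yau (\cite{Au,Yau}), a compact complex manifold with ample canonical bundle has a unique K\"ahler metric with ${\rm Ric}(g)=-g$. In a family $\{X_t\}$, these metrics $g_t$, with K\"ahler forms $\omega_t$, define the \WP metric
\[
g_{WP}(\partial_t,\partial_t)=\int_{X_t}|A|^2\omega_t^n,
\]
where $A$ is the harmonic Kodaira-Spencer form. When the family degenerates, one wants to know how fast $g_t$ converges and how far away the singular fibre is. For curves there are precise answers, due to Masur and Wolpert (\cite{Ma,Wo}).

In higher dimensions the limits are supplied by algebraic geometry. A {\em stable family} is a flat projective morphism $\pi:\X\to B$ with semi-log canonical fibres such that $K_{\X/B}$ is ${\bf Q}$-Cartier and relatively ample. We always assume that the general fibre is smooth and connected, and that $B$ is a disc or a normal projective variety. A {\em stable degeneration} is a stable family over the disc with $X_t$ smooth for $t\ne0$. Any projective degeneration of canonically polarized manifolds becomes stable after a base change and a change of the central fibre. The possible fibres are parametrized by the projective moduli space of Koll\'ar, Shepherd-Barron and Alexeev (KSBA); see \cite{HX,K3}.

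Convergence of $g_t$ was first proved by Tian (\cite{Ti}), for smooth $\X$ and a normal crossing central fibre without triple points. Leung and Lu (\cite{LL}) and Ruan (\cite{R1}) allowed all simple normal crossings, and Ruan (\cite{R2}) treated toroidal degenerations. Tian and Ruan also proved in their cases that the \WP metric is incomplete. Berman and Guenancia (\cite{BG}) constructed a \ke metric $g_0$ on the regular part of every stable variety. Song (\cite{So}) proved that $g_t\to g_0$ smoothly on this regular part for every stable degeneration. Song, Sturm and Wang (\cite{SSW1,SSW2}) extended the convergence to arbitrary sequences and proved that the \WP metric has continuous local potentials on the KSBA space.

These general results give no rate, and continuity of a potential does not bound distances. To our knowledge, finiteness of the \WP distance has been open beyond the toroidal case, even in one parameter. Our first two theorems remove the assumptions on the singularities from both main theorems of \cite{R1}, and make the first of them quantitative.

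\begin{theorem}\label{A}
Let $\pi:\X\to B$ be a stable degeneration.

(1) Let $W\Subset X_0\setminus{\rm Sing}(X_0)$ be open, and let $\psi_t:\overline W\to X_t$ be embeddings depending smoothly on $t$, with $\psi_0={\rm id}$. Then for every $k$ and all small $t$,
\[
\|\psi_t^*g_t-g_0\|_{C^k(W)}\le \frac{C}{|\log|t||}.
\]

(2) There are open sets $U_t\subset X_0\setminus{\rm Sing}(X_0)$ and holomorphic embeddings $\iota_t:U_t\to X_t$ such that
\[
{\rm Vol}(X_t\setminus\iota_tU_t)+{\rm Vol}(X_0\setminus U_t)+\int_{U_t}|\iota_t^*\omega_t^n-\omega_0^n|\le\frac{C}{|\log|t||}.
\]
\end{theorem}

\begin{theorem}\label{B}
Let $\pi:\X\to B$ be any projective family over the disc such that $X_t$ is smooth with ample canonical bundle for $t\ne0$. Then near $t=0$,
\[
\omega_{WP}\le C\,\frac{i\,dt\wedge d\bar t}{|t|^2\,|\log|t||^3}.
\]
In particular, $t=0$ is at finite \WP distance.
\end{theorem}

This bound is optimal in every dimension. By \cite{Ma}, it is attained by the product of a nodal degeneration of curves with a fixed manifold.

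Now let $M$ be a normal projective variety with a finite morphism to the KSBA space, whose general point represents a manifold. For example, $M$ can be the normalization of any component of the moduli space that contains a manifold. Let $M^\circ$ be a nonempty Zariski open set of smooth points representing manifolds, on which $\omega_{WP}$ is a K\"ahler form. The next theorem settles the remaining part of Conjecture 1.1 of \cite{SSW1}, which is restated in \cite{SSW2}.

\begin{theorem}\label{C}
$(M^\circ,g_{WP})$ has finite diameter, and the inclusion $M^\circ\subset M$ extends to a homeomorphism from its metric completion onto $M$.
\end{theorem}

The proofs in \cite{Ti,R1} use an explicit metric that is quasi-isometric to $g_t$. No such model is known in general, so we work with potentials, in three steps. First, we present all fibres as branched covers of one projective space. Two nearby fibres are then biholomorphic outside a thin tube around the discriminant. Second, we determine the \ke potential inside the tube, up to an error concentrated in codimension two. Third, we move potentials from one fibre to the other and compare their energies. This bounds the oscillation of the \WP potential. A mean value inequality, which we deduce from the curvature formula of Schumacher and To-Yeung (\cite{Sch,TY}), turns this into a pointwise bound for the metric.

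The first step is section 2, and the second occupies sections 3 and 4. Theorems \ref{A}, \ref{B} and \ref{C} are proved in sections 5, 6 and 7.

\medskip
\noindent{\bf Notation:} The fibre dimension is $n\ge2$, and $dd^c=i\partial\bar\partial$. The letters $c,C$ denote positive constants independent of $t$. Distances in $\X$ and $B$ are measured by smooth metrics on the ambient spaces. Monge-Amp\`ere measures of bounded functions are those of Bedford and Taylor (\cite{BT}); they put no mass on proper subvarieties.

\se{Construction of the background metric}
We work over a small neighborhood of a point $b\in B$. Fix a large and divisible $m$, and embed $\X$ in $B\times\PP^N$ by $mK_{\X/B}$. Let $\Z\subset\X$ be the set of singular points of fibres, and put
\[
\ell=\max\{4,\,-\log\dist(\cdot,\Z)\}.
\]

Choose general homogeneous coordinates $z_0,\dots,z_N$, and write $z=(z_0,\dots,z_n)=(\zeta,y)$ with $y=z_n$. The map $p=[z]:X_t\to\PP^n$ is finite, of some degree $d$. The image of $X_t$ under $[z:z_{n+1}]$ has an equation $P_t(z,z_{n+1})$, holomorphic in $t$ and monic of degree $d$ in $z_{n+1}$. Let $\Delta_t(z)$ be its discriminant, of degree $d'$. Since $X_b$ is reduced, $\Delta_b\ne0$. Outside $\{\Delta_t=0\}$, $p$ is an unramified covering.

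General position gives two further properties. The coefficient of $y^{d'}$ in $\Delta_b$ is nonzero, so $q=[\zeta]$ is a finite map from $\{\Delta_t=0\}$ to $\PP^{n-1}$. Also, for general $\zeta$ the polynomial $\Delta_b(\zeta,\cdot)$ has at most double roots. Indeed, a general curve section of $X_b$ is nodal, and so is its general plane projection. In a general pencil of lines, each member that is not transverse to this plane curve has one simple tangency or passes through one node.

The $z_j$ are pluricanonical forms on the fibres. Our background form and volume form are
\[
\chi=\frac1m dd^c\log|z|^2,\qquad \mu_t=\Big(\sum_{j=0}^n z_j\bar z_j\Big)^{1/m}.
\]
We use the same letter for an object on $\PP^n$ and its pullback. We write $\chi_v=\chi+dd^cv$ and $V=\int_{X_t}\chi^n$. For a homogeneous polynomial $Q(z)$ of degree $k>0$, put
\[
r[Q]=c_0-\frac1{mk}\log\frac{|Q|^2}{|z|^{2k}},\qquad r_t=r[\Delta_t],
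\]
where the constant $c_0$ is chosen so that $r[Q]\ge4$. Then $-r[Q]$ is $\chi$-psh, and $dd^cr[Q]=\chi$ where $Q\ne0$.

Let $\vartheta$ be the standard generator of $K_{\PP^n}(n+1)$. Then $J=(p^*\vartheta)^m$ is a section of ${\cal O}(m(n+1)+1)$ on $\X\setminus\Z$. It extends to $\X$ by normality, and it vanishes only where $\Delta_t$ does. We have $\mu_t=|z|^{2/m}|J|^{-2/m}|\vartheta|^2$, so the \L ojasiewicz inequality gives
\begin{equation}\label{dens}
c\,\chi^n\le\mu_t\le e^{Cr_t}\chi^n .
\end{equation}

A point of $\X\setminus\Z$ lies off the discriminant for a general choice of coordinates. We can therefore fix finitely many coordinate systems as above whose discriminants have exactly $\Z$ as their common zero set in $\X$. By \L ojasiewicz,
\begin{equation}\label{multi}
c\,\ell\le\min r_t\le C\ell,
\end{equation}
where the minimum is over these systems. Their volume forms $\mu_t$ are uniformly comparable. Unless we say otherwise, we use the first system.

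\begin{prop}\label{iden}
There is $k_0$ with the following property. If $s$ is large and $|t-t'|\le e^{-k_0s}$, then over $\{r_t<4s\}\subset\PP^n$ there is a biholomorphism $\iota$ from $X_t$ to $X_{t'}$ with $p\circ\iota=p$ and $|\log(\iota^*\mu_{t'}/\mu_t)|\le e^{-s}$. It depends holomorphically on $t'$, and is the identity for $t'=t$.
\end{prop}
\pf Take $|z|=1$ and $r_t<4s$. The roots of $P_t(z,\cdot)$ are bounded and $e^{-Cs}$-separated. By Rouch\'e's theorem, each has exactly one root of $P_{t'}(z,\cdot)$ within distance $e^{Cs}|t-t'|$. By Lagrange interpolation, the remaining coordinates are polynomials in $(z,z_{n+1})$, holomorphic in $t$, divided by $\partial P_t/\partial z_{n+1}$. This defines $\iota$, which moves points by at most $e^{Cs}|t-t'|$. Finally, $J$ is Lipschitz and $|J|\ge e^{-Cs}$ on this region. \eop

\begin{prop}\label{mass}
$\mu_t(\{r_t<s\})\le Cs^n$ for all $s\ge1$ and all $t$ near $b$.
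\end{prop}
\pf By \cite[Theorem 2.1]{AK}, there are modifications $B'\to B$ and ${\cal Y}\to\X\times_BB'$, with $B'$ and ${\cal Y}$ smooth, such that ${\cal Y}\to B'$ is toroidal and all singular fibres lie over the toroidal boundary $H\subset B'$. Over the disc, take a log resolution instead. The pair $(\X\times_BB',\pi^{-1}H)$ is log canonical (\cite[Theorem 4.54]{K3}). So the $z_j$ pull back to relative pluricanonical forms with at most logarithmic poles, along divisors lying over $H$.

In a toroidal chart, the equations $t_i$ of $H$ are monomials in the equations $x_j$ of these divisors. On a fibre we have $c\prod|t_i|\le|x_j|\le1$. The measure $\mu_t$ is at most a constant times the Lebesgue measure in $n$ variables, each of which is either some $\log x_j$ or a bounded coordinate. Hence $\mu_t(X_t)\le C(1+|\log\prod|t_i||)^n$.

Given any $t$, lift it to $B'$ and move it to a point $t'$ with $|t-t'|\le e^{-k_0s}$ and all $|t'_i|\ge ce^{-k_0s}$. By proposition \ref{iden}, $\mu_t(\{r_t<s\})\le2\mu_{t'}(X_{t'})\le Cs^n$. \eop

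\se{Estimates of the \ke potential}
On a smooth fibre, write
\[
\omega_t=\chi+dd^c\varphi_t,\qquad\omega_t^n=e^{\varphi_t}\mu_t.
\]
Changing the coordinate system changes $\varphi_t$ by a uniformly bounded function. We use two standard facts.

\medskip
(S) Let $v$ be a continuous $\chi$-psh function on an open subset of $X_t$, possibly with poles along a divisor. If $\chi_v^n\ge e^v\mu_t$ off the poles and $v\le\varphi_t$ on the boundary, then $v\le\varphi_t$. This is the comparison principle applied to $\{v>\varphi_t\}$.

\medskip
(K) Let $\theta$ be a fixed multiple of the Fubini-Study form on $\PP^k$. If $g\ge0$ and $\int g\log^{k+1}(2+g)\,\theta^k\le\Lambda$ with $\Lambda\ge1$, there is a continuous $\theta$-psh function $u$ with $|u|\le C$ and $(\theta+dd^cu)^k\ge c\Lambda^{-1}g\,\theta^k$. This is Ko\l odziej's theorem (\cite{Ko}), applied to the density $c\Lambda^{-1}g+{\rm const}$.

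\medskip
Bounds like the next one, with sharper exponents, appear in \cite{DGG,SSW2,Ta}. We prove the uniform version that we need.

\begin{prop}\label{C0}
With $K=2n+1$, we have $-K\log\ell-C\le\varphi_t\le C$. In particular, $\varphi_t\ge-K\log r_t-C$.
\end{prop}
\pf The maximum of $\varphi_t$ over the fibres of $p$ is a $\chi$-psh function on $\PP^n$. Its exponential has bounded integral, by (\ref{dens}) and $\int e^{\varphi_t}\mu_t=V$. This gives the upper bound.

For $0<\epsilon\le\frac12$, let $g=e^{-\epsilon r_t}p_*\mu_t/\chi^n$. By (\ref{dens}) and proposition \ref{mass},
\[
\int g\log^{n+1}(2+g)\,\chi^n\le C\int r_t^{n+1}e^{-\epsilon r_t}\mu_t\le C\epsilon^{-K}.
\]
Take $u$ from (K). Since $p^*p_*\mu_t\ge\mu_t$, (S) applies to $\frac12u-\epsilon r_t+K\log\epsilon-C$. At a given point choose $\epsilon=1/r_t$, which gives $\varphi_t\ge-K\log r_t-C$. Do this in each coordinate system and use (\ref{multi}). \eop

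\begin{prop}\label{tail}
Let $r=r_{t'}$ for some $t'$ near $b$, and let $0<\epsilon\le1$. Suppose $v\le0$ is a bounded $\chi$-psh function on a smooth fibre $X_t$, and $v>1-\epsilon r$ on $\{r\ge s\}$. Then $\int_{\{r\ge s\}}\chi_v^n\le C\epsilon$. In particular,
\begin{equation}\label{noloss}
\int_{\{r_t\ge s\}}\omega_t^n\le C\,\frac{\log s}{s}\qquad(s\ge2).
\end{equation}
\end{prop}
\pf Let $w=1-\epsilon\min(r,R)$. For large $R$ we have $\{r\ge s\}\subset\{w<v\}\subset\{r>1/\epsilon\}$. The comparison principle gives
\[
\int_{\{r\ge s\}}\chi_v^n\le\int_{\{r>1/\epsilon\}}\chi_w^n\le\int_{\{r>1/\epsilon\}}\chi^n+(1-(1-\epsilon)^n)V\le C\epsilon,
\]
because $\int r\chi^n\le C$. For (\ref{noloss}), take $v=\varphi_t-C$ and $\epsilon=C'\log s/s$. \eop

\begin{prop}\label{smooth}
For fixed $s$, in the local coordinates given by $p$ on $\{r_t<s\}$, the metrics $\omega_t$ are uniformly positive and $\varphi_t$ is uniformly bounded in every $C^k$.
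\end{prop}
\pf Let $T=\tr_{\omega_t}\chi$. The Chern-Lu inequality gives $\tr_{\omega_t}dd^c\log T\ge-1-C_1T$. Also $\tr_{\omega_t}dd^c(\varphi_t+\frac12r_t)=n-\frac12T$, and $\varphi_t+\frac12r_t\ge-C$. The maximum principle for $\log T-(2C_1+2)(\varphi_t+\frac12r_t)$ gives $T\le e^{Cr_t}$. Since $\omega_t^n\le e^{Cr_t}\chi^n$, the forms $\omega_t$ and $\chi$ are uniformly equivalent on $\{r_t<s+1\}$. The Evans-Krylov and Schauder estimates finish the proof. \eop

\se{Construction of the approximate metric}
In this section and the next, $\pi$ is a stable degeneration and $b=0$. Thus $\Z={\rm Sing}(X_0)$, and $\ell\le C|\log|t||$ on $X_t$.

In the definitions of $\chi$, $\mu_t$ and $r[Q]$, we now replace $|z|$ by a regularized maximum of $|\zeta|$ and a small multiple of $|z|$. Then $\chi\ge0$, and on a neighborhood $\N\subset\PP^n$ of $\{\Delta_0=0\}$ the form $\chi$ is pulled back by $q$ from a multiple of the Fubini-Study form of $\PP^{n-1}$. The change adds fixed smooth functions to $\varphi_t$ and $r_t$, and the proof of proposition \ref{tail} needs only $\chi\ge0$. So all the propositions above remain true.

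We first replace the exponent $K$ by $2$, at the cost of an error in codimension two.

\begin{prop}\label{two}
There are homogeneous polynomials $G_t(\zeta)$, holomorphic in $t$ and with $G_0\ne0$, such that
\[
\varphi_t\ge-2\log r_t-2n\log r[G_t]-C.
\]
\end{prop}
\pf Let $G_t$ be the resultant in $y$ of $\Delta_t$ and $\partial_y\Delta_t+l(\zeta)\partial_y^2\Delta_t$, where $l$ is a general linear form. Since $\Delta_0(\zeta,\cdot)$ has no triple root for general $\zeta$, we have $G_0\ne0$. Put $\sigma=r[G_t]$. It suffices to work on $\N_0=\{r_t>s_0\}\Subset\N$ with $s_0$ large and fixed, since $\varphi_t\ge-C$ elsewhere.

Fix $\zeta$ with $|\zeta|=1$. Let $y_i$ be the roots of $\Delta_t(\zeta,\cdot)$, and let $\delta(y)=\min|y-y_i|$. If three roots lie in a set of diameter $\eta$, then $\partial_y\Delta_t$ and $\partial_y^2\Delta_t$ are $O(\eta)$ at these roots. Hence, with $\kappa=c|G_t(\zeta)|$ and $c$ small, no disc of radius $5\kappa$ contains three roots.

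On $\N$ write $p_*\mu_t=f\,i\,dy\wedge d\bar y\wedge\chi^{n-1}$. Then $f$ is a constant times the sum of $|J|^{-2/m}$ over the sheets. Along a ramification divisor of index $k$, $J$ vanishes to order $m(k-1)$, and $p^*\Delta_t$ vanishes to order at least $k(k-1)$. So $\Delta_t^m/J^2$ is holomorphic on $X_t$. It follows that on any disc in the $y$-line, $f\prod|y-y_i|$ is subharmonic, where the product is over the roots in that disc.

Let $h(\zeta)$ be the integral of $f$ over the part of the $y$-line where $\delta\ge\kappa/2$, within $\N$. We claim that
\begin{equation}\label{whit}
f\delta^2\le Ch\quad\mbox{on }\N_0.
\end{equation}
If $\delta(y)\ge\kappa$, this is the mean value inequality on the disc of radius $\delta(y)/2$ about $y$. If $\delta(y)<\kappa$, one of the circles about $y$ of radius $2\kappa$ or $4\kappa$ has distance at least $\kappa$ from all roots. It encloses $j$ roots, where $j=1$ or $2$, and $f\le Ch\kappa^{-2}$ on it. The maximum principle gives $f(y)\delta(y)^j\le Ch\kappa^{j-2}$, which implies (\ref{whit}).

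Where $\delta\ge\kappa/2$ we have $r_t\le C\sigma$. So (\ref{dens}) and proposition \ref{mass} give $h\le e^{C\sigma}$ and $\int_{\{\sigma<R\}}h\chi^{n-1}\le CR^n$ on $\PP^{n-1}$. For small $\epsilon'$, (K) now gives a function $u$ on $\PP^{n-1}$ with $|u|\le C$ and
\[
\chi_u^{n-1}\ge c\,\epsilon'^{\,2n}e^{-\epsilon'\sigma}h\,\chi^{n-1}.
\]

For small $\epsilon$, let $u_1=\sum_i(|y-y_i|/|\zeta|)^{2\epsilon/(md')}$. This function is continuous and uniformly bounded on $\N$, and $dd^cu_1\ge-C\epsilon\chi$. Since $|\Delta_t|\le C\delta$, the restriction of $dd^cu_1$ to a $y$-line is at least $c\,\epsilon^2e^{-\epsilon r_t}\delta^{-2}\,i\,dy\wedge d\bar y$. Put $v=u_1+\frac14u-\epsilon r_t-\epsilon'\sigma$. By (\ref{whit}), on $\N_0$,
\[
\chi_v^n\ge c\,(C\epsilon\chi+dd^cu_1)\wedge\chi_u^{n-1}\ge c\,\epsilon^2\epsilon'^{\,2n}e^{v}\mu_t.
\]
By (S), $\varphi_t\ge v+2\log\epsilon+2n\log\epsilon'-C$. At a given point choose $\epsilon=c/r_t$ and $\epsilon'=c/\sigma$. \eop

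From now on write $r=r_0$. Let $D$ be the union of the $(n-1)$-dimensional components of $\Z$. Let $D'$ be the union of the other components of $X_0\cap\{\Delta_0=0\}$. Since $X_0$ is nodal in codimension one, $\X$ has the form
\begin{equation}\label{node}
\{x_1x_2=t^k\}\times{\bf C}^{n-1}
\end{equation}
near a general point of $D$. Let $\Sigma$ be a subvariety of $D\cup D'$, of dimension at most $n-2$, that contains the following three sets: $\Z\cap D'$; the points of $D$ where (\ref{node}) fails; and the zeros on $D$ of the polynomial $G_0$ of each of our coordinate systems. Choose a nonconstant homogeneous polynomial $F(\zeta)$ vanishing on $q(\Sigma)$, and put
\[
\tau=r[F].
\]

For $x\in X_t$, let $\Lambda=\min(r,|\log|t||)$. By \L ojasiewicz,
\[
\dist(x,D\cup D')\le Ce^{-c\Lambda},\qquad\dist(x,\Z)+\dist(x,D')\ge e^{-C\tau}.
\]
So, for a large constant $a$, a point with $\Lambda\ge a\tau$ satisfies exactly one of
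\[
\dist(x,D)\le e^{-c\Lambda}\quad\mbox{(a {\em neck} point)},\qquad\ell\le C\tau\quad\mbox{(an {\em ordinary} point)}.
\]
For large $a$ there is a gap between the two conditions. Hence the type of a point is locally constant on $\{\Lambda\ge a\tau\}\subset\X$.

\begin{prop}\label{both}
$|\varphi_t+2\log\ell|\le C\log\tau$ on $X_t$.
\end{prop}
\pf {\em Lower bound.} Fix a large $C'$. If $\ell\le C'\tau$, use proposition \ref{C0}. Otherwise, the point of $\Z$ nearest to $x$ lies in $D$, at distance at least $e^{-C\tau}$ from $\Sigma$. By \L ojasiewicz, $r[G_t](x)\le C\tau(x)$ in each coordinate system. Now apply proposition \ref{two} in a system with $r_t(x)\le C\ell(x)$.

{\em Upper bound.} Let $x\in X_t$ and $\ell_0=\ell(x)$. Since $\varphi_t\le C$, we may assume that $\ell_0$ is large and $\tau(x)\le\sqrt{\ell_0}$. Then $x$ is a neck point. Work in an affine chart $z_j=1$, $j<n$, in which $|\zeta(x)|\le\sqrt n$. Choose a linear disc $\Gamma$ centered at $\zeta(x)$ with $\tau\le C$ on $\partial\Gamma$. By compactness of $\PP^{n-1}$, the constant can be taken independent of $x$.

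Let $\Gamma'$ be the component of $\Gamma\cap\{\tau<c'\ell_0\}$ containing $\zeta(x)$, with $c'$ small. Let $Y$ be the set of neck points $x'\in X_t$ over $\Gamma'$ with $\Delta_0(x')=\Delta_0(x)$. On $Y$ we have $\Lambda\ge c\ell_0$. Since the type is locally constant, $Y\to\Gamma'$ is a finite branched covering. So the maximum $w$ of $\varphi_t+\frac1m\log|\zeta|^2$ over its fibres is subharmonic, and $w\le C$.

Over $\partial\Gamma$, a point of $Y$ lies in one of finitely many charts (\ref{node}), with $|x_1|,|x_2|\le e^{-c\ell_0}$. There $\mu_t$ is comparable to the Lebesgue measure in $\log x_1$ and the last $n-1$ variables. The point is the center of a polydisc mapping to $X_t$, of radius $c\ell_0$ in $\log x_1$ and radius $c$ in the other variables. The Schwarz lemma for volume forms gives $\omega_t^n\le C\ell_0^{-2}\mu_t$ at this point. Thus $w\le-2\log\ell_0+C$ over $\partial\Gamma$.

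On the rest of $\partial\Gamma'$ we have $\tau=c'\ell_0$. Apply the maximum principle to $w+C\ell_0^{-1}(\log\ell_0)\log|F|^2$. It gives
\[
\varphi_t(x)\le-2\log\ell_0+C+C\tau(x)\ell_0^{-1}\log\ell_0\le-2\log\ell_0+C.
\]
\eop

We now construct the approximate potential. Fix a large $L$, put $s=L/k_0$, and consider all $t$ with
\begin{equation}\label{range}
e^{-4L}\le|t|\le e^{-L}.
\end{equation}
Proposition \ref{iden} identifies each of these fibres with $X_0$ over $\{r<4s\}$. Put $\hat\tau=\min(\tau,\sqrt s)$.

\begin{prop}\label{app}
There are continuous $\chi$-psh functions $\phi_t\le\varphi_t$ on $X_t$ such that:

(1) $\phi_t$ is independent of $t$ over $\{r<4s\}$, and the numbers $\int_{X_t}\phi_t\,\chi_{\phi_t}^j\wedge\chi^{n-j}$ are independent of $t$;

(2) $\varphi_t-\phi_t\le C\log\hat\tau$ on $\{r>s/2\}$;

(3) $|\phi_t|\le C\log s$, and on $\{r>s/2,\ \tau<\sqrt s\}$ there is a locally constant function $\kappa$ with $|\phi_t-\kappa|\le C\log\tau$.
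\end{prop}
\pf Let $K_1$ exceed $K$ and the constant of proposition \ref{both}. After adding constants to $r$ and $\tau$ and enlarging $a$, we may assume $r,\tau\ge2K_1+2$. Let ${\cal T}=\{r>a\tau,\ \tau<\sqrt s\}\subset\PP^n$. Set $\lambda=2a\tau$ at ordinary points over ${\cal T}$, and $\lambda=s$ at all other points. Define
\[
\phi_t=\max\{-2\log\min(r,\lambda)-2K_1\log\tau,\ -K_1\log s\}-C_1.
\]
Near $\partial{\cal T}$, either $\min(r,\lambda)=r$ or the maximum is the constant. So the jump in $\lambda$ has no effect. Since $dd^c(-\log r)\ge-\chi/r$, and similarly for $\tau$, the function $\phi_t$ is continuous and $\chi$-psh. Everywhere we have $\ell\le C\min(r,\lambda)$ and $\ell\le Cs$. So propositions \ref{C0} and \ref{both} give $\phi_t\le\varphi_t$ for a large constant $C_1$.

Locally, $\phi_t$ is the pullback of one of two functions on $\PP^n$. These are independent of $t$ and differ only on ${\cal T}$. The identifications preserve the type of a point, because they depend continuously on $t$. For the same reason, the number of ordinary points over a point of ${\cal T}$, counted with multiplicity, is independent of $t$. This proves (1).

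Where $\tau\ge\sqrt s$, (2) follows from $\varphi_t\le C$. The rest of $\{r>s/2\}$ lies over ${\cal T}$. At its neck points $cs\le\ell\le Cs$, so both $\varphi_t$ and $\phi_t$ are $-2\log s+O(\log\tau)$. At its ordinary points both are $O(\log\tau)$. This proves (2) and (3). \eop

The error $\log\hat\tau$ can be as large as $\frac12\log s$. The next proposition shows that it is bounded on average.

\begin{prop}\label{cln}
Let $(I,I')$ be either $([s,\infty],(s/2,\infty])$ or $([s,2s],(s/2,3s))$. Let $v$ be a function on $X_t\cap\{r\in I'\}$ with $2\chi+dd^cv\ge0$ and $|v-\phi_t|\le C\log\hat\tau$. Then
\[
\int_{\{r\in I\}}\log\hat\tau\ (2\chi+dd^cv)^n\le\frac Cs.
\]
\end{prop}
\pf For $R=2^j$ with $4\le R\le\sqrt s$, let $Q=\{r\in I,\ R\le\hat\tau\le2R\}$. Let $Q'=\{r\in I',\ R/2<\tau<4R\}$ if $4R<\sqrt s$, and $Q'=\{r\in I',\ \tau>R/2\}$ otherwise. By proposition \ref{app}(3), on $Q'$ the function $v$ is within $C\log R$ of a locally constant function $\kappa$.

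Consider the closed positive currents, with bounded potentials,
\[
\alpha=\frac\chi s+dd^ce^{-r/s},\qquad\beta=\frac\chi R+dd^ce^{-\tau/R},\qquad\Theta=\chi+\alpha+\beta.
\]
Off $\{\Delta_0=0\}$ we have
\begin{equation}\label{alpha}
\alpha=(1-e^{-r/s})\frac\chi s+e^{-r/s}\frac{dr\wedge d^cr}{s^2},
\end{equation}
and similarly for $\beta$. Choose cutoff functions $\xi_0,\dots,\xi_n$ supported in $Q'$, with $\xi_0=1$ on $Q$ and $\xi_{j+1}=1$ on the support of $\xi_j$. We take each to be the product of a fixed function of $r/s$ and a fixed function of $\tau/R$. Then $\pm dd^c\xi_j\le C\xi_{j+1}\Theta$.

Let $S$ be a product of $n-1$ factors, each equal to $\Theta$ or $2\chi+dd^cv$. Integration by parts gives
\[
\int\xi_j(2\chi+dd^cv)\wedge S=\int(2\xi_j\chi+(v-\kappa)dd^c\xi_j)\wedge S\le C\log R\int\xi_{j+1}\Theta\wedge S.
\]
After $n$ such steps, $\int_Q(2\chi+dd^cv)^n\le C(\log R)^n\int_{Q'}\Theta^n$.

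On $\N$, both $\chi$ and $\beta$ come from $\PP^{n-1}$. Therefore
\[
\Theta^n\le Ce^{-r/s}s^{-2}\,dr\wedge d^cr\wedge(\chi+\beta)^{n-1}.
\]
On a $y$-line, $-r$ is a multiple of the logarithm of the modulus of a polynomial, plus a constant. So the integral of $d^cr$ over a level set of $r$ is constant, and $\int e^{-r/s}s^{-2}dr\wedge d^cr\le C/s$ on each line. On $\PP^{n-1}$, the class of $\beta$ is that of $\chi/R$, and $\int\tau\chi^{n-1}\le C$. So $\int_{\{\tau>R/2\}}(\chi+\beta)^{n-1}\le C/R$. Altogether,
\[
\int_Q(2\chi+dd^cv)^n\le\frac{C(\log R)^n}{sR}.
\]
Multiply by $\log2R$ and sum over $R$. \eop

\se{Convergence of \ke metrics via complex Monge-Amp\`ere}
{\bf Proof of theorem \ref{A}:} Let $t,t'$ satisfy (\ref{range}), and identify the two fibres over $\{r<4s\}$. Put
\[
w=\varphi_t-\varphi_{t'},\qquad T=\sum_{j=0}^{n-1}\omega_t^j\wedge\omega_{t'}^{n-1-j}.
\]
Then $dd^cw\wedge T=\omega_t^n-\omega_{t'}^n$, and $\log(\omega_t^n/\omega_{t'}^n)=w+O(e^{-s})$. Kato's inequality gives
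\[
dd^c|w|\wedge T\ge{\rm sign}(w)(\omega_t^n-\omega_{t'}^n)\ge|\omega_t^n-\omega_{t'}^n|-Ce^{-s}\omega_t^n.
\]

Let $\eta$ be a fixed cutoff function of $r/s$, equal to $1$ for $r\le s$ and to $0$ for $r\ge2s$. On $\{s\le r\le2s\}$ we have $dd^c\eta\le C\alpha$ by (\ref{alpha}), and $|w|\le C\log\hat\tau$ by proposition \ref{app}. With $v=\frac12(\varphi_t+\varphi_{t'})+e^{-r/s}$, we also have $\alpha\wedge T\le C(2\chi+dd^cv)^n$. Hence proposition \ref{cln} gives
\[
\int_{\{r<s\}}|\omega_t^n-\omega_{t'}^n|\le\int|w|\,dd^c\eta\wedge T+Ce^{-s}\le\frac CL.
\]
The same proposition, with $v=\varphi_t$ or $v=\varphi_{t'}$, shows that $\{r\ge s\}$ has volume at most $C/L$ in both fibres.

Let $U_t=X_0\cap\{r<|\log|t||/k_0\}$. Let $\iota_t:U_t\to X_t$ be the map of proposition \ref{iden}, and let $\nu_t$ be the measure $\iota_t^*\omega_t^n$, extended by zero to $X_0$. We have shown that $\|\nu_t-\nu_{t^2}\|\le C/|\log|t||$ in total variation. Summing along $t,t^2,t^4,\dots$, we find a limit within $C/|\log|t||$ of $\nu_t$. This limit is $\omega_0^n$, since $g_t\to g_0$ locally on the regular part (\cite{So}). This proves (2).

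For (1), fix $s_1$ and consider $w=\varphi_t\circ\iota_t-\varphi_0$ on $X_0\cap\{r<s_1+1\}$, where $\omega_0^n=e^{\varphi_0}\mu_0$. By (2) and proposition \ref{smooth}, $\|w\|_{L^1}\le C/|\log|t||$. Subtracting the two Monge-Amp\`ere equations gives a linear elliptic equation for $w$. Its coefficients are uniformly smooth and uniformly elliptic, and its right side $\log(\iota_t^*\mu_t/\mu_0)$ is $O(|t|)$ in every $C^k$. So $\|w\|_{C^k}\le C/|\log|t||$ on $\{r<s_1\}$.

The maps $\psi_t$ and $\iota_t$ differ by $O(|t|)$ in every $C^k$, so the estimate for $\psi_t^*g_t$ follows on this set. As the coordinate system varies, such sets cover $\overline W$. \eop

\se{\WP metric near degeneration}
We begin with a mean value inequality whose constant depends only on the dimension.

\begin{prop}\label{mv}
For every smooth family of canonically polarized $n$-folds over the unit disc,
\[
g_{WP}(\partial_t,\partial_t)\big|_{t=0}\le C_n\int_{\{|t|<3/4\}}\omega_{WP}.
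\]
\end{prop}
\pf Let $A_k$ be the harmonic part of $A\wedge\dots\wedge A$ ($k$ factors). It represents a holomorphic section of $R^k\pi_*\Lambda^kT_{\X/B}$. Put $f_k=\|A_k\|_{L^2}^2$. Then $f_1=g_{WP}(\partial_t,\partial_t)$, $f_{n+1}=0$, and all $f_k$ are locally bounded. If some $f_k$ vanishes identically off a discrete set, so do the later ones, and we omit them.

The curvature formula for these direct images (\cite{Sch,TY}; see also \cite{BPW}) gives, outside a discrete set,
\begin{equation}\label{curv}
\partial_t\partial_{\bar t}f_k\ge c_n\frac{f_k^2}{f_{k-1}}-C_nf_{k+1},\qquad f_0=V.
\end{equation}
Indeed, the formula bounds the left side from below by the squared norm of the harmonic part of the contraction of $A_k$ with $\bar A$, minus that of the harmonic part of $A\wedge A_k$. The first of these forms has inner product $f_k$ with $A_{k-1}$, and the second is $A_{k+1}$. Since the $f_k$ are locally bounded, (\ref{curv}) holds on the whole disc in the sense of distributions.

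Let $\eta$ be a cutoff function supported in $\{|t|<3/4\}$ and equal to $1$ on $\{|t|\le1/2\}$. Put $I_k=\int\eta^{2k}f_k$. Testing (\ref{curv}) against $\eta^{2k+2}$ and using the Cauchy-Schwarz inequality, we get for $k\ge2$
\[
I_k^2\le I_{k-1}\int\eta^{2k+2}\frac{f_k^2}{f_{k-1}}\le C_nI_{k-1}(I_k+I_{k+1}).
\]
Since $I_{n+1}=0$, descending induction gives $I_k\le C_nI_{k-1}$. So all $I_k$ are at most $C_nI_1$.

The sum $f=f_1+\dots+f_n$ satisfies $\partial_t\partial_{\bar t}f\ge-C_nf$. The mean value inequality for subsolutions bounds $f$ almost everywhere near $0$ by $C_n\int_{\{|t|<1/2\}}f\le C_nI_1$. As $f_1$ is continuous, the result follows. \eop

We return to a stable family over any base. For a bounded $\chi$-psh function $v$ on a smooth fibre, let
\[
E(v)=\frac1{n+1}\sum_{j=0}^n\int_{X_t}v\,\chi_v^j\wedge\chi^{n-j},\qquad\Psi(t)=E(\varphi_t).
\]
We use the standard properties of this energy (see \cite{BB}):
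\begin{equation}\label{en}
E(v)-E(u)=\frac1{n+1}\sum_{j=0}^n\int(v-u)\chi_v^j\wedge\chi_u^{n-j}\le\int(v-u)\chi_u^n.
\end{equation}
Taking $u=\varphi_t$ and using $x\le e^x-1$, we get
\begin{equation}\label{var}
\Psi(t)\ge E(v)-\int_{X_t}e^v\mu_t+V.
\end{equation}

Over a disc of smooth fibres, the fibre integral of $(\chi+dd^c\varphi)^{n+1}$ is $(n+1)\omega_{WP}$ (\cite{Sch}). Since $\chi$ comes from $\PP^n$, we have $\chi^{n+1}=0$, and therefore $dd^c\Psi=\omega_{WP}$. Thus proposition \ref{mv} shows that every holomorphic map $\gamma$ from the unit disc to the locus of smooth fibres near $b$ satisfies
\begin{equation}\label{osc}
|\gamma'(0)|_{WP}^2\le C_n\,{\rm osc}(\Psi\circ\gamma).
\end{equation}

\begin{prop}\label{glue}
Let $X_t,X_{t'}$ be smooth, with $t,t'$ within $e^{-k_0s}$ of a point $t_*$. Put $r=r_{t_*}$ and identify the fibres over $\{r<4s\}$. Let $\phi\le\varphi_t$ and $\phi'\le\varphi_{t'}$ be continuous $\chi$-psh functions that agree over $\{r<4s\}$ and satisfy $E(\phi)=E(\phi')$. Then there is a $\chi$-psh function $v$ on $X_t$ with $\phi\le v\le\varphi_t$ and
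\[
\Psi(t)-\Psi(t')\le\int_{\{r\ge s\}}(\varphi_t-\phi)\,\chi_v^n+\int_{\{r\ge s\}}\omega_{t'}^n+Ce^{-s}.
\]
\end{prop}
\pf Let $\eta$ be the cutoff function of section 5. Let $v$ be the largest $\chi$-psh function below $f=\eta\varphi_t+(1-\eta)\phi$. Then $\phi\le v\le f\le\varphi_t$, and $v=\phi$ on $\{r\ge2s\}$. Since $f$ is continuous, $\chi_v^n$ is carried by $\{v=f\}$ (\cite{BT}). By (\ref{en}),
\[
\Psi(t)-E(v)\le\int(\varphi_t-v)\chi_v^n=\int(1-\eta)(\varphi_t-\phi)\chi_v^n.
\]

Define $v'$ on $X_{t'}$ to be $v$ over $\{r<4s\}$ and $\phi'$ over $\{r>2s\}$. This is a $\chi$-psh function. The identity in (\ref{en}) gives $E(v')-E(\phi')=E(v)-E(\phi)$, because both sides are the same integral over $\{r\le2s\}$. Hence $E(v')=E(v)$. Also
\[
\int e^{v'}\mu_{t'}\le(1+Ce^{-s})\int_{\{r<2s\}}e^{\varphi_t}\mu_t+\int_{\{r\ge2s\}}e^{\varphi_{t'}}\mu_{t'}\le V+Ce^{-s}+\int_{\{r\ge s\}}\omega_{t'}^n.
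\]
Now apply (\ref{var}) to $v'$. \eop

\noindent{\bf Proof of theorem \ref{B}:} The statement concerns only the punctured disc, and it is unchanged by a base change $t\mapsto t^k$. So we may assume that $\pi$ is a stable degeneration.

Let $t,t'$ satisfy (\ref{range}). Apply proposition \ref{glue} with $t_*=0$ and the functions $\phi_t,\phi_{t'}$ of proposition \ref{app}. On $\{r>s/2\}$ we have $0\le v-\phi_t\le\varphi_t-\phi_t\le C\log\hat\tau$. So proposition \ref{cln} bounds both integrals by $C/s$. By symmetry,
\[
|\Psi(t)-\Psi(t')|\le C/L.
\]
Given a small $t$, take $L=\frac12|\log|t||$. The disc $\gamma(\xi)=te^{L\xi}$, $|\xi|<1$, stays in the range (\ref{range}). By (\ref{osc}), $L^2|t|^2g_{WP}(\partial_t,\partial_t)\le C/L$. \eop

Over a base of any dimension, a constant approximate potential gives almost the same bound.

\begin{prop}\label{crude}
Fix $C_0$. Suppose that $L$ is large, $|t-t'|\le e^{-L}$, and $\ell\le C_0L$ on both $X_t$ and $X_{t'}$. Then $|\Psi(t)-\Psi(t')|\le C(\log L)^2/L$.
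\end{prop}
\pf By proposition \ref{C0}, both potentials lie between $-C\log L$ and $C$. Apply proposition \ref{glue} with $t_*=t$, $s=L/k_0$ and $\phi=\phi'=-C\log L$. By proposition \ref{tail}, $\chi_v^n$ and $\omega_{t'}^n$ both give mass at most $C\log L/L$ to $\{r\ge s\}$. \eop

\se{Completion of the \WP metric}
Let $M$ be as in theorem \ref{C}. There is a finite surjective morphism $B\to M$, with $B$ a normal projective variety carrying a corresponding stable family (\cite[Proposition 2.7]{K1}). Removing a proper subvariety of $M^\circ$ does not change distances or the completion. So we may assume that $B\to M$ is \'etale over $M^\circ$.

\begin{prop}\label{ext}
The \WP distance on $M^\circ$ extends to a continuous pseudo-distance $\bar d$ on $M$.
\end{prop}
\pf Take a resolution $\tilde B\to B$ such that the preimage of $M\setminus M^\circ$ is a simple normal crossing divisor $H$. Consider a holomorphic disc $\gamma$ in $\tilde B$ that stays at distance at least $e^{-2L}$ from $H$, and whose image in $B$ has diameter at most $Ce^{-L/2}$. By \L ojasiewicz, $\ell\le CL$ on its fibres. Proposition \ref{crude} and (\ref{osc}), applied on a finite cover of $B$ by small neighborhoods, give
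\begin{equation}\label{disc}
|\gamma'(0)|_{WP}\le CL^{-1/2}\log L.
\end{equation}

Work in a chart with coordinates $(t_j)$, in which $H=\{t_1\cdots t_k=0\}$. Suppose $\min_{j\le k}|t_j|=|t_i|=e^{-\lambda}$. The disc $t_i\mapsto t_ie^{\lambda\xi/2}$ shows that $|t_i\partial_i|_{WP}\le C\lambda^{-3/2}\log\lambda$ at this point. Given $t\notin H$, replace each $|t_j|$, $j\le k$, by $\max(|t_j|,e^{-\lambda})$, keeping the arguments fixed. As $\lambda$ decreases from $\infty$ to $L$, only the smallest coordinates move. So this path has length at most
\[
C\int_L^\infty\lambda^{-3/2}\log\lambda\,d\lambda\le CL^{-1/2}\log L.
\]
It ends in the region where $|t_j|\ge e^{-L}$ for all $j\le k$. In this region, linear discs of radius $\frac12e^{-L}$ show that the \WP norm is at most $Ce^LL^{-1/2}\log L$ times the Euclidean norm.

If $|t-t'|\le e^{-L}$, the endpoints of the two paths can be joined within this region by a path of Euclidean length at most $Ce^{-L}$. Thus
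\begin{equation}\label{mod}
d_{WP}(t,t')\le CL^{-1/2}\log L\qquad\mbox{whenever }|t-t'|\le e^{-L}.
\end{equation}
So the pullback of the distance of $M^\circ$ extends to a continuous pseudo-distance on $\tilde B$.

Next consider an irreducible curve in a fibre of $\tilde B\to B$. Away from finitely many points, it is locally a closed disc on which each $t_j$, $j\le k$, vanishes either identically or nowhere. Replace the identically vanishing ones by $e^{-L}$. The new disc has image of diameter at most $Ce^{-L}$ in $B$, so (\ref{disc}) applies to it and to its subdiscs. Letting $L\to\infty$, we see that the pseudo-distance vanishes on the disc, and by continuity on the curve. The fibres of $\tilde B\to B$ are connected and projective, so the pseudo-distance descends to $B$.

Finally, $B\to M$ is open, because it is finite and $M$ is normal. So two points of $B$ with the same image are limits of pairs of general points with the same image in $M^\circ$. Their pseudo-distance is therefore zero, and we obtain $\bar d$. \eop

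It remains to show that $\bar d$ separates points. We regard a smooth fibre as a metric measure space, with the measure $\omega_t^n$ and the truncated distance $\rho_t=\min(\dist_{g_t},1)$.

\begin{prop}\label{seg}
If $t,t'$ are joined by a path of smooth fibres of \WP length $\epsilon$, there is a volume preserving diffeomorphism $\Phi:X_t\to X_{t'}$ with
\[
\int_{X_t\times X_t}|\rho_{t'}(\Phi x,\Phi x')-\rho_t(x,x')|\le C\epsilon.
\]
\end{prop}
\pf Lift the path by the vector field that is orthogonal to the fibres with respect to $\chi+dd^c\varphi$. Its flow preserves the K\"ahler forms of the fibres, and its $\bar\partial$ is the harmonic form $A$ (\cite{Sch}). After pulling back by the flow, we have Einstein metrics $g$ on one manifold, with a fixed volume form and $|\dot g|\le C|A|$.

At almost every time and for almost every pair $(x,x')$, the derivative of $\rho(x,x')$ is at most $C\int|A|$ in absolute value, the integral being along the minimizing geodesic. The derivative vanishes if this geodesic has length greater than $1$. We now argue as in the segment inequality of Cheeger and Colding (\cite{CC0}). Write $x'$ in polar coordinates about $x$. The Jacobian is at most $C_n$ by Bishop's inequality, and the geodesic flow preserves the Liouville measure. Hence
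\[
\int_{X\times X}|\dot\rho|\le C_n\int_X|A|\,\omega^n\le C_nV^{1/2}\|A\|_{L^2}.
\]
Integrate along the path. \eop

\begin{prop}\label{lim}
Let $t_k\to b$ in $B$, with $X_{t_k}$ smooth. After passing to a subsequence, the metric measure spaces $X_{t_k}$ converge, without loss of volume, to a complete space $Y$. The Riemannian manifold $Y^{reg}$ of its regular points determines $X_b$ up to finitely many possibilities.
\end{prop}
A finer description of $Y$ is given in \cite{SSW1}. We will not need it.

\medskip
\pf Let $X^*=X_b\setminus\{\Delta_b=0\}$. By propositions \ref{iden} and \ref{smooth}, a subsequence of $\omega_{t_k}$ converges smoothly on $X^*$. By (\ref{noloss}), the limit has volume $V$. Choose a base point in each component of $X^*$. Pass to a subsequence along which their mutual distances converge in $[0,\infty]$, and keep one point from each group at finite distance. Let $Y$ be the disjoint union of the pointed Gromov-Hausdorff limits, with the truncated distance.

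These limits are noncollapsed limits of Einstein manifolds. By \cite{CC}, their volumes converge. Their regular sets are open, connected and of full measure, and the convergence on them is smooth. So $Y^{reg}$ is a \ke manifold containing $X^*$ as an open set of full measure. By (\ref{noloss}), no volume escapes from the base points. This proves the first claim.

A connected Riemannian manifold with ${\rm Ric}=-g$ has only finitely many parallel orthogonal complex structures. Indeed, each of them is a contraction of the curvature tensor, through its Ricci form, and so lies in the holonomy algebra. Hence any two of them commute. We may therefore suppose that the complex structure of $Y^{reg}$ is also given.

Let $\bar X$ be the normalization of $X_b$, and $\bar D$ the conductor divisor. Let ${\cal S}=\bigoplus_{j\ge0}H^0(\bar X,jm(K_{\bar X}+\bar D))$. Let ${\cal R}$ be the graded ring of holomorphic sections of the bundles $jmK$ on $Y^{reg}$ that are bounded in the \ke norm. Since $\varphi_t\le C$, such a section is bounded on $X^*$ in the Fubini-Study norm, and so extends to $\bar X$. Thus ${\cal R}\subset{\cal S}$.

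Conversely, let $Q(z_0,\dots,z_N)$ be any homogeneous polynomial. By proposition \ref{C0}, the squared \ke norm of $\Delta_tQ$ on $X_t$ is at most $C_Qe^{-r_t}r_t^{C_Q}$, which is uniformly bounded. So $\Delta_bQ\in{\cal R}$. The ring ${\cal S}$ is the normalization of the homogeneous coordinate ring of $X_b$. Hence there is a homogeneous $\sigma_0\in{\cal R}$, not identically zero on any component, with $\sigma_0{\cal S}\subset{\cal R}$.

It follows that a meromorphic section $\sigma$ of $jmK$ on $Y^{reg}$ belongs to ${\cal S}$ exactly when there is a homogeneous $\sigma_1\in{\cal R}$, not identically zero on any component, with $\sigma_1\sigma^i\in{\cal R}$ for all $i\ge0$. For if this holds, then $\sigma$ is a rational section on the normal variety $\bar X$ and can have no poles. So $Y^{reg}$ determines ${\cal S}$ as a ring of pluricanonical forms. It therefore determines $\bar X={\rm Proj}\,{\cal S}$, and also $\bar D$, which is the polar divisor of these forms.

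Finally, $X_b$ is determined by $(\bar X,\bar D)$ and an involution of the normalization of $\bar D$ that preserves the different (\cite[Chapter 5]{K2}). This normalization, with the different, is a log canonical pair with ample log canonical class. Its automorphism group is finite (\cite{KP}). \eop

\noindent{\bf Proof of theorem \ref{C}:} Suppose that $\bar d$ vanishes on a pair of distinct points of $M$. Then there are paths in $M^\circ$ whose lengths tend to zero and whose endpoints tend to these two points. Lift the paths to $B$. A subsequence of the lifts converges in the Hausdorff sense to a compact connected set $\Gamma\subset B$ with more than one point. So $\Gamma$ is infinite. We may also assume that the fibres over the initial points converge to a space $Y$ as in proposition \ref{lim}.

Given $b\in\Gamma$, choose points on the lifted paths that converge to $b$. Let $Y_b$ be a subsequential limit of their fibres. By proposition \ref{seg}, for every $j$ the matrix of mutual distances of $j$ random points has the same distribution in $Y$ and in $Y_b$. Gromov's reconstruction theorem (\cite[$3\frac12.5$]{Gr}) says that a complete separable metric space with a probability measure of full support is determined by these distributions. So $Y_b$ is isometric to $Y$, and $Y_b^{reg}$ is isometric to $Y^{reg}$.

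By proposition \ref{lim}, only finitely many varieties occur among the $X_b$, $b\in\Gamma$. The map from $B$ to the moduli space is finite, so $\Gamma$ is finite. This is a contradiction.

Thus $\bar d$ is a continuous distance on the compact space $M$, and so it induces the topology of $M$. Since $M^\circ$ is dense, $(M,\bar d)$ is its completion, and it has finite diameter. \eop

\noindent{\bf Remark:} Two of our estimates may not be sharp. For curves, Wolpert's expansion (\cite{Wo}) gives the rate $|\log|t||^{-2}$ on compact sets, and we have not proved this rate in theorem \ref{A}(1). Also, the modulus of continuity (\ref{mod}) over a base of any dimension exceeds the optimal one-parameter modulus $L^{-1/2}$ of theorem \ref{B} by the factor $\log L$.

\end{document}
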